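\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathsf B}
\newcommand{\Lo}{\mathcal L}
\newcommand{\Hi}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The critical two-sided level-set]{On the critical two-sided level-set of the 2D Gaussian free field: convergence to CLE$_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the scaling limit of two-sided level-set percolation for the two-dimensional discrete Gaussian free field at every level. Below a critical level, connection probabilities decay exponentially. At and above it, the cluster of the boundary converges to a two-valued set of the continuum field. At the critical level itself, the limit is the carpet of CLE$_4$.
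\end{abstract}
\maketitle

\section{Introduction}

The discrete Gaussian free field (DGFF) $\vp$ in a planar domain of diameter $N$ has typical values of order $\sqrt{\log N}$. Its two-sided level-set $\{|\vp|\le a\}$ therefore has vanishing density. Gao and Zhang \cite{GZ} proved that a macroscopic path in this set must have length at least $N^{1+\eps}$. They asked whether such paths exist for a fixed $a$, and whether the set has a scaling limit. Fang and Xu \cite{FX} recently answered the first question positively, so the model has a phase transition. Here we answer the second question at every level, including the critical one.

Let $D$ be a smooth Jordan domain or a square. Let $\vp_N:\mathbb Z^2\to\mathbb R$ vanish outside $ND$ and have density proportional to $\exp(-\frac12\sum_{\{x,y\}}(\vp_N(x)-\vp_N(y))^2)$, the sum being over edges. (The field of \cite{GZ} is twice ours.) A vertex is \emph{open} if $|\vp_N|\le a$ there, and \emph{blocked} otherwise. Open paths use nearest-neighbor steps, while blocked paths may also use diagonal steps. Put
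\[
\Lambda_N=\partial D\cup\{x/N:\ x\in ND\text{ is joined to }\mathbb Z^2\setminus ND\text{ by an open path}\}.
\]
The rescaled field converges to the continuum Gaussian free field $h$. Let $\lambda=\sqrt{\pi/8}$. For $\beta\ge\lambda$, the two-valued set $\A_{-\beta,\beta}$ is the thin local set of $h$ with boundary values $\pm\beta$ \cite{ASW}. It is a function of $h$, and $\A_{-2\lambda,2\lambda}$ is the carpet of the conformal loop ensemble CLE$_4$.

\begin{thm}\label{thm:main}
There are $a_c\in(0,\infty)$ and a strictly increasing function $\beta:[a_c,\infty)\to[2\lambda,\infty)$, not depending on $D$, with the following properties.
\begin{itemize}
\item[(a)] If $a<a_c$ and the disc $B(x,2R)$ lies in $ND$, then an open path from $x$ reaches distance $R$ with probability at most $C_ae^{-c_aR}$.
\item[(b)] If $a\ge a_c$, then $(\vp_N,\Lambda_N)$ converges in law to $(h,\A_{-\beta(a),\beta(a)})$, with the Hausdorff metric on sets.
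\item[(c)] $\beta(a_c)=2\lambda$. Thus the critical cluster converges to the CLE$_4$ carpet.
\end{itemize}
\end{thm}

\begin{rem}\label{rem:cross}
The level $a_c$ is the exact threshold in the first question of \cite{GZ}, and it belongs to the percolating phase. Indeed, for $a\ge a_c$ every macroscopic rectangle in the bulk has an open crossing with probability bounded below; see Section~\ref{sec:end}.
\end{rem}

\begin{rem}
The sets $\A_{-\beta,\beta}$ with $\lambda\le\beta<2\lambda$ never occur. When $a$ decreases through $a_c$, the effective level disappears abruptly at the value $2\lambda$. This resembles the universal jump at a Berezinskii--Kosterlitz--Thouless transition. We do not compute $a_c$, or $\beta(a)$ for $a>a_c$, and we obtain no rate of convergence.
\end{rem}

\begin{ques}
Is the logarithm of the correlation length of order $(a_c-a)^{-1/2}$ as $a\uparrow a_c$? What is the chemical distance exponent at $a_c$?
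\end{ques}

\subsection{Background}
Schramm and Sheffield \cite{SS1,SS2} proved that a contour line of the interpolated DGFF converges to SLE$_4$. Aru, Lupu and Sep\'ulveda \cite{ALS2,ALS3}, following Lupu \cite{L2}, found the limits of one-sided level-sets on the cable graph. These results do not produce a lattice path satisfying an upper and a lower bound together, because high and low vertices can join to block it.

Aru, Garban and Sep\'ulveda \cite{AGS} showed that the analogue of $\Lambda_N$ degenerates for vector-valued fields, and conjectured a constant threshold in the scalar case. Gao, Nolin and Qian \cite{GNQ} found crossings at levels of order $\sqrt{\log\log N}$. They also proved the analogue of (a) for subcritical loop soups. Part (a) is a standard finite-size argument, and our contribution is (b) and (c). From \cite{FX} we use one statement, and only to see that $a_c<\infty$: for large $a$, the field in $[-2N,2N]^2$ has an open crossing of $[-N,N]^2$ with probability at least $1/2$, for all $N$. The value $2\lambda$ in (c) is the threshold for a connectivity property of the continuum sets \cite{AS}.

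\subsection{Notation conventions}
We write $Q(x,r)=x+[-r,r]^2$. An \emph{$\ell$-box} $\B$ is a square of the grid of mesh $\ell$. Its concentric dilation by $k$ is $k\B$, and $\vp_\B$ is the average of $\vp$ over $\B$. Constants $c,C$ change from line to line, and w.h.p.\ means with probability tending to one.

We extend every DGFF to the cable graph, the union of the edges, by Brownian bridges, and call the result a \emph{field}. A path in the cable graph is \emph{$t$-high} if $\vp>t$ on it, and \emph{$t$-low} if $\vp<t$ on it. A random set $\mathcal B$ of $\ell$-boxes is \emph{$p$-sparse} if $\PP(S\subset\mathcal B)\le p^{|S|}$ for every finite $S$.

\subsection{Outline of the proof}
We compare open and blocked paths with high and low paths, whose limits are known. Let $\beta$ be the least height such that macroscopic open paths follow $\beta$-low paths. Section~\ref{sec:pre} collects the tools. The main one says that a sparse set has small harmonic measure in every connected set simultaneously.

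In Section~\ref{sec:bridge} we show that blocked paths cannot form bridges over $\beta$-low paths. Otherwise such bridges would appear all along the level lines of $h$. The boundary values of an open cluster would then be strictly below $\beta$, and $\beta$ could be lowered.

Section~\ref{sec:class} uses the loop soup. If $\beta<2\lambda$, changing the sign of a cluster creates a bridge. If $\beta\ge2\lambda$, the absence of bridges forces each blocked path to follow a $(\beta-2\lambda)$-high path or a $(2\lambda-\beta)$-low path. This gives (b). In Section~\ref{sec:multi} we show that when $\beta>2\lambda$, changes of sign along blocked paths become polynomially rare with the scale, even if $a$ is slightly decreased. This gives (c).

Averaging boundary values against harmonic measure goes back to \cite{SS1}; see also \cite{DL}. Improving an optimal constant to reach a contradiction is in the spirit of \cite{GM}. Controlling chains of clusters by an arm exponent larger than $2$ is the strategy of \cite{GNQ} for subcritical soups.

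\section{Preliminaries}\label{sec:pre}

\subsection{Properties of the two-dimensional DGFF}
We use the strong Markov property \cite{L1}, the Beurling estimate, and the following three facts.

\smallskip
\emph{Shifts.} Let $g$ vanish outside the domain and have Dirichlet energy $\mathcal E(g)$. By the Cameron--Martin formula, the laws of $\vp$ and $\vp+g$ are within $\mathcal E(g)^{1/2}$ in total variation, and
\begin{equation}\label{eq:CM}
\PP(\vp+g\in E)\le e^{\mathcal E(g)/\eps}\,\PP(\vp\in E)^{1-\eps},\qquad 0<\eps<1 .
\end{equation}
Apply this to a cutoff of the harmonic part in the Markov decomposition. It follows that, on a compact subset of the rescaled domain, changing the domain or the bounded boundary values, or adding a smooth function, gives mutually contiguous laws. We refer to this as \emph{contiguity}.

\smallskip
\emph{Isomorphism} \cite{LJ,L1,ALS2}. For boundary values $u\ge0$, $\vp^2/2$ is the occupation field of a loop soup of intensity $1/2$ together with an independent Poisson process of boundary excursions. The excursions from $x$ to $y$ have weight $u(x)u(y)/2$. The clusters are the sign clusters of $\vp$. Those containing an excursion are positive, and the others have independent uniform signs. Hence $|\vp|$ satisfies the FKG inequality, increases stochastically with $u$, and dominates independent zero-boundary fields in disjoint subdomains.

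\smallskip
\emph{Nets.} Let $J$ be a compact connected polygonal region of the rescaled domain. A \emph{net} in $J$ is a union of long-way crossings, one for each $\eps\times3\eps$ or $3\eps\times\eps$ rectangle of the $\eps$-grid in $J$. The mesh $\eps$ is always fixed, and small compared with the geometry at hand. The excursions following a given tube have measure bounded below. So for a field with boundary value $0$, a $(-M)$-high net exists with probability at least $1-Ce^{-cM^2}$. By \eqref{eq:CM}, a $t$-high net exists with probability bounded below, for each $t$.

\begin{lem}\label{lem:insert}
Suppose the boundary value is constant. Let $U$ be open, $J\subset U$ and $M>0$. If an event $E$ depends only on $|\vp|$ and is increasing in the values of $|\vp|$ on $U$, then
\[
\PP(E,\ |\vp|>M\text{ on a net in }J)\ge c(J,U,M)\,\PP(E).
\]
If the boundary value is nonnegative, we may require the net to be $M$-high.
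\end{lem}
\begin{proof}
The loops inside $U$ contribute $\psi^2$ to $\vp^2$, where $\psi$ is a zero-boundary field in $U$. Condition on all other loops and excursions, and apply FKG to $E$ and the event that $|\psi|>M$ on a net. For the last assertion, given $|\vp|$ the net is positive with probability at least $1/2$.
\end{proof}

For a square $Q$, let $O_Q$ be the oscillation on $\frac34Q$ of the harmonic extension of $\vp$ from $\partial Q$.

\begin{lem}\label{lem:sparse}
Suppose the boundary value is constant and all squares below lie in the domain.
\begin{itemize}
\item[(i)] If the rings $Q_i\setminus\frac78Q_i$, $i\le n$, are disjoint, then $\EE\exp(c\sum_iO_{Q_i}^2)\le C^n$.
\item[(ii)] For each $\ell$-box, let $E_\B$ be an event determined by the field in $k\B$. Suppose $\PP(E_\B)\le p$ for the field in $2k\B$ with any constant boundary value. Then $\{\B:E_\B\text{ occurs}\}$ is $C_kp^{c_k}$-sparse. This remains true if we add to $\vp$ a function with gradient at most $1/\ell$.
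\end{itemize}
\end{lem}
\begin{proof}
We have $\EE O_Q^2\le C$ by Dudley's inequality. By the Dirichlet principle and the Poincar\'e inequality, $O_Q(f)^2$ is at most $C$ times the energy of $f$ in the ring. Gaussian concentration for $(\sum_iO_{Q_i}^2)^{1/2}$ gives (i).

For (ii), extract from a given set of boxes a fixed fraction for which the squares $2k\B$ are disjoint. Condition on the field outside these squares. The events become independent, and by \eqref{eq:CM} each has probability at most $\min(1,Ce^{CO_{2k\B}^2}p^{1/2})$. Bound this minimum by a small power of its second term and use (i).
\end{proof}

\subsection{The continuum structure associated with the cable graph}
We use the following known results. All convergences are in the Hausdorff metric and joint with the field, and all limits are functions of $h$. The cited statements allow varying domains, so by rescaling they are not restricted to dyadic meshes.

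\begin{itemize}
\item[(C1)] \cite[Theorems 1--3]{ALS3}. For boundary value $t$, the sign clusters of $\vp-t$, ordered by diameter, converge together with their signs. The limits are distributed as the closed clusters of the critical Brownian loop soup. They are disjoint compact subsets of $D$, finitely many have diameter above any $\eps>0$, and a fixed point a.s.\ lies in none.
\item[(C2)] \cite{ALS1,ALS2}. If $t$ is at least the boundary values, the set of points joined to the boundary by $t$-low paths converges to the first passage set $\A^t$. For a constant boundary value, $\A^t$ is the only local set containing $\partial D$ such that $t$ minus the conditional mean of $h$ is a nonnegative measure carried by the set. High paths give $\A_t$ in the same way, and $\A_{-\beta,\beta}=\A_{-\beta}\cap\A^\beta$.
\item[(C3)] \cite{ASW,AS,ALS3}. Let $\mathsf C$ be a negative cluster in (C1). The interior of its outer boundary is disjoint from $\A_{t-2\lambda}$. The complementary components of $\mathsf C$ are Jordan domains on the sphere. Their boundaries are loops of the iterated sets $\A_{-\lambda,\lambda}$. Each boundary is covered by finitely many members of a countable family of level lines of height $t-\lambda$. Each of these is a simple curve, run in a complementary component of a local set with piecewise constant boundary values, and traces no boundary arc of that component.
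\item[(C4)] \cite{SS2,ALS2}. Take \emph{Dobrushin values}: $t-2\lambda$ on one arc (the low arc) and $t$ on the other (the high arc). The level line $\Gamma$ between the arcs is an SLE$_4$, locally determined by $h$. Let $F^-$ be the $t$-low cluster of the low arc and $F^+$ the $(t-2\lambda)$-high cluster of the high arc. In the limit they lie on the corresponding closed sides of $\Gamma$, and their frontiers converge to $\Gamma$.
\end{itemize}
By (C1), FKG and a finite covering,
\begin{equation}\label{eq:small}
\PP(\text{all clusters meeting a given compact set have diameter below }\eps)\ge c .
\end{equation}

A \emph{limit} means a subsequential limit in law of the rescaled field and its collections of paths, realized almost surely. An \emph{open continuum} is a Hausdorff limit of open paths that is not a point. Blocked, $t$-high and $t$-low continua are defined likewise. Unless stated otherwise, they lie in the open domain. Let $\Hi_t$ and $\Lo_t$ be the unions of all $t$-high and all $t$-low continua. Only countably many $t$ are used at a time.

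For boundary value $t$, these two sets are the unions of the positive and of the negative clusters. By contiguity, $\Hi_t\cap\Lo_t=\emptyset$ for every field. By Sierpi\'nski's theorem, a continuum covered by clusters lies in one cluster.

\begin{lem}\label{lem:dual}
Almost surely, the following holds for every closed polygonal disc $J\subset D$ and every continuum $K\subset\Lo_t$ in its interior.
\begin{itemize}
\item[(i)] $K$ is contained in a limit of connected $t$-low subsets of $J$.
\item[(ii)] $K$ lies in the closure of a Jordan domain $O\subset J$ such that no $(t-2\lambda)$-high continuum meets both $O$ and $\partial J$.
\end{itemize}
\end{lem}
\begin{proof}
By contiguity take boundary value $t$. Fix a smaller disc containing $K$ in its interior. Add a smooth $f\ge0$ which vanishes on this disc, and is very large on a ring that contains $\partial J$ in its interior and extends close to $\partial D$. With probability close to one, $\vp+f$ has a $t$-high net in the ring, joined to $\partial D$ by a $(t-2\lambda)$-high path.

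Now $K$ lies in one negative cluster of $\vp+f-t$, which the net confines to $J$. This gives (i). Let $O$ be the interior of its outer boundary. A continuum as in (ii) crosses the net, so it lies in the set $\A_{t-2\lambda}$ of the new field. This is excluded by (C3) and contiguity.
\end{proof}

Let $A$ be a closed set and $9r\le\dist(y,A)\le10r$. We write $W_\delta=W_\delta(A,y)$ for the component of $y$ in $\{x:\dist(x,A)>\delta r,\ |x-y|<r/\delta\}$.

\begin{lem}\label{lem:probe}
Let $A$ be a connected subset of the cable graph with bounded complement, and consider the field off $A$ with boundary value $0$. For large $r$, uniformly in $A$ and $y$:
\begin{itemize}
\item[(i)] if $\theta>0$, then with probability at least $c(\theta)$ a $(-\theta)$-high path joins $B(y,r)$ to $A$ inside $B(y,15r)$;
\item[(ii)] given $\delta,\eps>0$ there is $\eta>0$ such that, with probability at least $1-\eps$, no sign cluster meets $W_\delta$ and leaves $W_\eta$.
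\end{itemize}
\end{lem}
\begin{proof}
By the Beurling estimate, the excursions making the connection in (i) have measure bounded below. So (i) follows from the isomorphism.

For (ii), take a sequence of counterexamples, center at $y$ and rescale by $r$. We may assume that $A$ converges. Let $g$ map the unit disc $\mathbb D$ conformally onto the component $W$ of $y$ in the complement of the limit, with $g(0)=y$. The field off $A$ is the field in $g(\varrho\mathbb D)$ plus an independent harmonic function. By the Beurling estimate, the variance of this function on a compact set is small when $\varrho$ is close to $1$. Hence
\begin{equation}\label{eq:smooth}
\text{on compact subsets of $W$, the two fields are close in total variation.}
\end{equation}
By (C1), the clusters in $g(\varrho\mathbb D)$ converge to subsets of clusters of the Brownian loop soup in $W$. By conformal invariance, those of the latter which meet a compact set stay in a larger compact set.
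\end{proof}

\subsection{Harmonic measure and explorations}
Let $\omega_A(z,\cdot)$ be the hitting distribution of $A$ for simple random walk $S$ started at $z$.

\begin{lem}\label{lem:harm}
Let $\mathcal B$ be a $p$-sparse set of $\ell$-boxes. For each $z$ there is a random $R\ge0$ with $\PP(R>0)\le Cp^c$ and $\PP(R>t\ell)\le Ct^{-c}$, such that
\[
\omega_A(z,\textstyle\bigcup\mathcal B)\le Cp^c\quad\text{for every infinite connected $A\subset\mathbb Z^2$ with }\dist(z,A)\ge R.
\]
\end{lem}
\begin{proof}
We may assume $p$ is small. Put $p_k=p^{(3/2)^k}$, $l_k=\lfloor p_k^{-1/8}\rfloor$, $L_0=\ell$ and $L_{k+1}=l_kL_k$. Let $\mathcal B_0=\mathcal B$, and let $\mathcal B_{k+1}$ consist of the $L_{k+1}$-boxes containing at least two boxes of $\mathcal B_k$. Since $l_k^4p_k^2\le p_{k+1}$, the set $\mathcal B_k$ is $p_k$-sparse.

Let $k_0$ be the least index such that, for all $k\ge k_0$, no box of $\mathcal B_k$ is within distance $l_kL_{k+1}$ of $z$. Then $\PP(k_0>k)\le Cp_k^{1/2}$. Set $R=100L_{k_0}1_{\{k_0>0\}}$. The bounds on $R$ follow from $L_{k+1}\le\ell p_k^{-3/8}$.

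Given $A$, write $\omega=\omega_A(z,\cdot)$. Let $k$ be maximal with $100L_k\le\dist(z,A)$, or $k=0$ if there is no such index. Then $k\ge k_0$, so $\omega(\mathcal B_k)\le Cl_k^{-c}$ by the Beurling estimate.

Let $j<k$, and let $\B$ be an $L_j$-box that meets $A$ and lies in the $L_{j+1}$-box $\B'$. A walk which has reached $3\B'$ gets to $\B$ before stopping with probability at most $Cl_j^{-c}$. It stops inside $7\B'$ with probability at least $c$. Thus $\omega(\B)\le Cl_j^{-c}\omega(7\B')$. A box $\B'\notin\mathcal B_{j+1}$ contains at most one box of $\mathcal B_j$, and therefore $\omega(\mathcal B_j)\le\omega(\mathcal B_{j+1})+Cl_j^{-c}$. Sum over $j$.
\end{proof}

We will apply this to the following \emph{exploration}. Fix $M>a$, and let $\vp$ be the field in $Q(0,N)$ with boundary value $-M-1$, extended by this constant. Let $F$ be the exterior together with the closure of the $(-M)$-low cluster of the boundary. Let $\mathcal S$ be a set of vertices, where membership of $v$ depends only on $v$ and $\vp(v)$.

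If $F$ has no circuit around the annulus $Q(0,0.9N)\setminus Q(0,0.8N)$, put $A=F$. Otherwise take the outermost such circuit. In the closed region that it bounds, let $\mathcal C$ be the union of the clusters of $\mathcal S$ containing a vertex of $F$. Let $A$ be the union of $F$ and the edges of those unit squares of the region that have a corner in $\mathcal C$.

Then $A$ is a connected stopping set. Given its $\sigma$-field $\F_A$, we have $\vp=m+\psi$, where $m=\EE[\vp\mid\F_A]$ is harmonic off $A$ and $\psi$ is a zero-boundary field off $A$. Outside the circuit, $m\le-M$.

Fix $z$. Let $\tau_r$ be the first time the walk from $z$ is within distance $10r$ of $A$, and $\omega_r$ the law of $S_{\tau_r}$. Let $\tau$ be the first time it is within distance $1$. Suppose $\mathcal B$ is a $p$-sparse set of boxes of side $\ell=o(N)$, and $r=o(N)$. Suppose also that each point of an $\F_A$-measurable set $\mathcal Y$ lies in $\bigcup\mathcal B$ with conditional probability at least $q$. On $\{\dist(z,A)\ge dN\}$, Lemma~\ref{lem:harm} gives
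\begin{equation}\label{eq:transfer}
q\,\omega_r(\mathcal Y)\le\EE[\omega_r(\textstyle\bigcup\mathcal B)\mid\F_A]\le Cp^c+\mathrm{err},\qquad \EE\,\mathrm{err}\le C(\ell/dN)^c .
\end{equation}

\begin{lem}\label{lem:flat}
Let $r_1>\dots>r_{I+1}\ge1$, with $r_{i+1}\le\eta r_i/100$ and $\dist(z,A)>10r_1$. Suppose $E_z(m(S_\tau)-t_0)_+^2\le C_1$. Then for some $r\in\{r_1,\dots,r_I\}$, outside a set of $\omega_r$-measure $C_1I^{-1/2}$, every $y$ with $m(y)\ge t_0$ satisfies $|m-m(y)|\le C_\eta I^{-1/4}$ on $W_{\eta/2}$.
\end{lem}
We call such a $y$ \emph{flat}. For flat $y$, the conditional law of $\vp$ on $W_\eta$ is within $C_\eta I^{-1/4}$ of that of $\psi+m(y)$ in total variation.
\begin{proof}
Let $X_i=m(S_{\tau_{r_i}})$. The nonnegative submartingale $Y_i=(X_i-t_0)_+$ satisfies $\sum_iE_z(Y_{i+1}-Y_i)^2\le C_1$. Choose $i$ whose term is at most $C_1/I$. Outside a set of measure $C_1I^{-1/2}$, we have $E_y|Y_{i+1}-Y_i|\le I^{-1/4}$. If also $m(y)\ge t_0$, then
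\[
E_y|X_{i+1}-m(y)|=2E_y(X_{i+1}-m(y))_+\le2I^{-1/4}.
\]
Apply Harnack's inequality to $x\mapsto E_x|X_{i+1}-m(y)|$.
\end{proof}

\begin{lem}\label{lem:contain}
Let $-M<t'<t$, and let $\bar m$ be the average of $m$ over $\ell$-boxes, where $1\le\ell=o(N)$. Suppose that
\begin{itemize}
\item[(i)] $\EE\,\bar m(x)_+^2\le C$ for all $x$;
\item[(ii)] $\PP(\dist(z,A)\ge dN,\ m(z)>t')\to0$ for every $d>0$ and every macroscopic position of $z$.
\end{itemize}
Then in every limit, the limit of $A$ is contained in $\A^t$.
\end{lem}
\begin{proof}
Since $\EE\bar m=-M-1$, we have $\EE|\bar m|\le C$. The average of $\vp$ over a square of side about $dN$ around a bulk point $x$ has variance of order $\log(1/d)$. On $\{\dist(x,A)\le dN\}$ its conditional variance is bounded, and its conditional mean is bounded in $L^1$. So this event has small probability when $d$ is small.

Let $O$ be the union of the $\ell$-boxes at distance more than $dN$ from $A$, where $d\to0$ slowly. The function $m$ is tight as a distribution and harmonic off $A$, hence equicontinuous at macroscopic distance from $A$. So (ii) gives $m\le t$ on $O$ w.h.p. The rescaled area of $O^c$ tends to zero in the square. By (i) and the Cauchy--Schwarz inequality, every limit of $(m-t)1_{O^c}$ is a nonpositive distribution.

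Let $\psi_O$ be the zero-boundary part of $\psi$ in $O$. By the Beurling estimate, $\psi_O+m$ has the same limit $h$ as $\vp$. Let $A'$ be the union of $O^c$ and the closures of the components of $\{\psi_O+m<t\}$ touching it. By the strong Markov property, $\psi_O+m=\psi'+\mu$, where, given $(A',\mu)$, $\psi'$ is a zero-boundary field off $A'$. Moreover $\mu=t$ off $A'$, $\mu\le t$ on $O$, and $\mu=m$ on $O^c$.

As $A'$ is connected, its Hausdorff convergence implies convergence of the Green's functions. So the limit of $A'$ is a local set with the property that characterizes $\A^t$ in (C2). Finally, $A\subset A'$.
\end{proof}

\subsection{The critical level}\label{sec:ac}
Let $\pi_n(a)$ be the probability that an open path joins $Q(0,n)$ to $\partial Q(0,2n)$, for the zero-boundary field in $Q(0,4n)$. Restrict a loop soup to the translates of this square by $n\mathbb Z^2$. The corresponding crossing events are finitely dependent, and they contain the crossing events of the full soup. By a Peierls argument there is $p_0>0$ such that the bound in Theorem~\ref{thm:main}(a) holds as soon as $\pi_n(a)<p_0$ for some $n$.

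Each $\pi_n$ is continuous and increasing, with $\pi_n(0)=0$. So the levels satisfying this criterion form an interval $[0,a_c)$ with $a_c>0$. We have $a_c<\infty$ by \cite{FX}. This proves (a). For $a\ge a_c$ we have $\pi_n(a)\ge p_0$ for all $n$, so open continua exist with positive probability in every limit.

\section{Blocked bridges are unlikely to exist}\label{sec:bridge}

In this section and the next, $a\ge a_c$ is fixed. Call $t$ an \emph{upper bound} if, in every limit, a.s.\ every open continuum is contained in $\Lo_t$. By contiguity, the choice of the field does not matter. Let $\beta=\beta(a)$ be the infimum of the upper bounds.

\begin{defi}
The height $t$ \emph{admits bridges} if the following holds. There are a closed polygonal disc $\Omega$, points $e_1,\dots,e_4$ in cyclic order on $\partial\Omega$, small disjoint discs $D_i=B(e_i,4\eps)$, and scales $N_k\to\infty$, such that at these scales, with probability bounded below, $\Omega$ contains both
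\begin{itemize}
\item a $t$-low path from $B(e_1,\eps)$ to $B(e_3,\eps)$ avoiding $D_2\cup D_4$;
\item a blocked path from $B(e_2,\eps)$ to $B(e_4,\eps)$ avoiding $D_1\cup D_3$, whose vertices in $D_2\cup D_4$ satisfy $\vp>a$.
\end{itemize}
\end{defi}

\begin{thm}\label{thm:bridge}
We have $0\le\beta<\infty$. The height $\beta$ is an upper bound and does not admit bridges.
\end{thm}

\subsection{Upper bounds from boundary values}
Let $f\ge0$ be a smooth compactly supported function of the rescaled square. Consider the exploration of $\mathcal S=\{|\vp+f|\le a\}$, with nearest-neighbor connections.

Put $Y(v)=\max_{|v'-v|\le5}|\vp(v')-\vp(v)|$. Within distance $1$ of $A$ we have $\vp\le a+Y$. The covariance matrix of $\nabla\vp$ has norm at most one, so $\{Y>j\}$ is $Ce^{-cj^2}$-sparse. Let $R_j$ be the radius given by Lemma~\ref{lem:harm} for this set. By Jensen's inequality, on $\{\dist(z,A)\ge R\}$,
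\[
E_z\,m(S_\tau)_+^2\le C+C\sum_{j\ge1}j\,\PP(R_j>(R-1)_+\mid\F_A).
\]
The sum has bounded expectation, which tends to zero as $R\to\infty$. Hence Lemma~\ref{lem:contain}(i) holds with $\ell=1$. There is also $C_1$, not depending on $M$ or $f$, such that
\begin{equation}\label{eq:L2}
\PP\big(\dist(z,A)\ge dN,\ E_z(m(S_\tau)+1)_+^2>C_1\big)\to0 .
\end{equation}

\begin{lem}\label{lem:crit}
Suppose that for some $M$ and $-M<t'<t$, condition (ii) of Lemma~\ref{lem:contain} holds for every $f$. Then $t$ is an upper bound.
\end{lem}
\begin{proof}
Let $\tilde\vp$ have boundary value $-M-1$. By contiguity it suffices to treat an open continuum of $\tilde\vp$ that joins a point $x$ of a small central disc $B(0,\rho)$ to $\partial B(0,4\rho)$. Choose $f$ vanishing on $B(0,2\rho)$, and very large on a ring that extends from $\partial B(0,3\rho)$ almost to the boundary. Put $\vp=\tilde\vp-f$.

With probability close to one, the set $F$ of $\vp$ contains a net in this ring. The open paths then meet $F$, so $x$ lies in the limit of $A$. By Lemma~\ref{lem:contain} and contiguity, $x$ lies in the set $\A^t$ of $\vp$. Since $f=0$ near $x$, we get $x\in\Lo_t$ for $\tilde\vp$.
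\end{proof}

By \eqref{eq:L2} and Lemma~\ref{lem:crit}, $\beta<\infty$. If $0$ were an upper bound, symmetry would place every open continuum in $\Lo_0\cap\Hi_0=\emptyset$. So $\beta\ge0$.

Let $E_t$ be the event that a $t$-low path crosses a given annulus. It increases with $t$, and $\PP(E_t\setminus E_\beta)\le C(t-\beta)$ by the shift estimate. By Lemma~\ref{lem:dual}(i), an open continuum across a slightly wider annulus forces $E_t$ for every $t>\beta$, and hence a.s.\ $E_\beta$. So $\beta$ is an upper bound.

\subsection{Blocked circuits along level lines}
Until the end of this section we assume that $\beta$ admits bridges at scales $N_k$.

\begin{prop}\label{prop:cover}
Rescale by $LN_k$, and consider a field with boundary value $\beta$ in a fixed square. Let $\xi$ be one of the level lines in (C3), and let $u<u'$ be fixed times. Consider the event that $\xi[u,u']$ avoids the boundary of its domain and that each of its points lies on an open continuum of diameter at least $1$. Its probability tends to zero as $L\to\infty$, uniformly over all limits in $k$.
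\end{prop}
\begin{proof}
\textbf{Step 1.} We work at scale $N_k$. Join $D_2$ to $D_4$ by a thick tube $T$ that runs outside $\Omega\cup D_1\cup D_3$ and passes around $e_1$. Let $\Sigma$ be the union of $\overline{B(e_1,\eps)}$ and an arc running outside $\Omega$ from $e_1$ into the inner half of $T$. Let $Q$ be a square containing all these sets. Let $E_Q$ be the event that a closed blocked path in $Q$ winds around a fixed small neighborhood of $\Sigma$.

Let $O\supset3Q$ be a smooth Jordan domain with Dobrushin values $\beta-2\lambda$ and $\beta$. Call it \emph{regular} if $\dist(Q,\partial O)$ is bounded above, and the harmonic measures of both arcs from the center of $Q$ are bounded below, by given constants. We claim that for regular $O$ and large $k$,
\begin{equation}\label{eq:steer}
\PP(E_Q,\ F^-\text{ and }F^+\text{ both meet }\Sigma)\ge c_0>0 .
\end{equation}

The bridge occurs with probability at least some $c_1$, by contiguity. Choose disjoint conformal half-discs $U^-,U^+$ on the two arcs, away from $2Q$. The excursions inside $U^\pm$ have infinite total measure in the limit. So there are compact sets $J^\pm\subset U^\pm$ such that, with probability at least $1-c_1/4$, both $F^\pm$ reach $J^\pm$ inside $U^\pm$. Join $J^-$ to $D_3$, and $J^+$ to $T$, by disjoint tubes outside $\Omega$.

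Add a smooth function that is very negative near $J^-$, its tube and $B(e_3,3\eps)$. Let it be very positive near $J^+$, its tube, $T$, $B(e_2,3\eps)$ and $B(e_4,3\eps)$, and zero away from these sets. This preserves both paths of the bridge and both connections to the boundary. With probability at least $1-c_1/4$ it creates a $\beta$-low net in the first region and a $\max(a,\beta)$-high net in the second.

The low path of the bridge now belongs to $F^-$, and the net in $T$ belongs to $F^+$. Both meet $\Sigma$. The blocked path, closed through the outer half of $T$, realizes $E_Q$. Now \eqref{eq:CM} gives \eqref{eq:steer}. All choices are uniform in $O$, because by Koebe's theorem the uniformizing maps range over a compact family.

\textbf{Step 2.} We pass to the limit in $E_Q$. Let $\psi$ be the zero-boundary field in $2Q$. Along a subsequence, $(\psi,1_{E_Q}(\psi))$ converges. Let $\tilde p$ be the conditional mean of the second limit given the first.

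For any field on a domain containing $3Q$, write $\vp=\psi+H$ in $2Q$. Let $\chi$ be a cutoff supported inside $2Q$ and equal to one on $Q$. Let $X$ be a bounded variable depending on the field outside $2Q$, and let $\Phi$ be bounded and continuous. Then
\[
\EE\big[X\Phi(\psi)1_{E_Q}(\vp)\big]=\EE\big[X\Phi(\psi-\chi H)1_{E_Q}(\psi)\,e^{\mathcal E(\psi,\chi H)-\mathcal E(\chi H)/2}\big].
\]
The function $\chi H$ converges with all its derivatives. So we can pass to the limit on the right and then undo the shift. We find that, given $h$ and the limiting events outside $2Q$, the limit of $E_Q$ has probability
\[
p_Q(h)=\tilde p(\psi+\chi H),
\]
where $h=\psi+H$ is now the continuum decomposition. This is a function of $h$ in $3Q$, and it is the same function for every ambient field.

Since $\Sigma$ is connected, \eqref{eq:steer} and (C4) give
\begin{equation}\label{eq:cont}
\EE\big[p_Q(h)1_{\{\Gamma\cap\Sigma\ne\emptyset\}}\big]\ge c_0 .
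\end{equation}
This extends to regular simply connected domains with rough boundary. Indeed, transport $(h,\Gamma)$ conformally to smooth domains increasing to $O$, and use contiguity and Lusin's theorem for $p_Q$. By transience of SLE$_4$, we may also stop $\Gamma$ when it leaves a large conformal half-disc around its starting point, losing only $c_0/2$.

\textbf{Step 3.} Return to scale $LN_k$, at which $Q$ has size of order $1/L$. Fix a small $\delta$ and an integer $n$. Let $\tau_1<\dots<\tau_n$ be the first times after $u$ at which $\xi$ is at distance $\delta/n,2\delta/n,\dots,\delta$ from $\xi(u)$. Up to a probability that vanishes with $\delta$, all of them precede $u'$. They do not depend on $L$.

At time $\tau_j$ a small half-disc in front of the tip is free. Place a lattice translate $Q_j$ of $Q$ there, at distance of order $1/L$ from the tip. Brownian motion from $Q_j$ can go around the tip in either direction. So for large $L$ the slit domain is regular for $Q_j$, with constants depending only on $Q$. The conformal half-disc of Step 2 shrinks to the tip as $L\to\infty$.

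Condition on $\xi[0,\tau_j]$, and on $h$ and the limiting events in $3Q_1,\dots,3Q_{j-1}$. Near the tip the boundary values are $\beta-2\lambda$ and $\beta$. All other boundary values, and the earlier squares, are at a distance that does not shrink with $L$. So in the shrinking half-disc, the conditional law of $h$ approaches the Dobrushin law in total variation.

By \eqref{eq:cont}, with conditional probability at least $c_0/2-o(1)$, the curve visits the translate of $\Sigma$ before time $u'$, without leaving the half-disc, and the limit of $E_{Q_j}$ occurs. The visited point is then surrounded by a small blocked circuit. It lies on no open continuum of diameter at least $1$. All $n$ attempts fail with probability at most $(1-c_0/2)^n+o(1)$.
\end{proof}

For an $r$-box $\B$, let $Z_\B$ be the set of points within distance $2$ of an open path in $50\B$ of diameter at least $r$. A pair $(A',y)$ is \emph{admissible} if $A'$ is closed, $y\in\B$, $9r\le\dist(y,A')\le10r$, and $A'\cap B(y,20r)\subset Z_\B$. Let $E^1_\B(\delta,\eta)$ be the event that, for some admissible pair, no $\beta$-low path in $100\B$ goes from $W_\delta(A',y)$ to within distance $\eta r$ of $A'$.

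\begin{lem}\label{lem:E1}
For every $p>0$ there are $L$ and $\delta$ with the following property. For every $\eta>0$ and all large $k$, if $r=LN_k$, then $\PP(E^1_\B(\delta,\eta))\le p$ for the field in $1000\B$ with any constant boundary value.
\end{lem}
\begin{proof}
If the boundary value is very large in absolute value, a blocked net makes $Z_\B$ empty with probability at least $1-p$. So we may assume it is bounded. Raising the field on $95\B\setminus60\B$ can only help $E^1_\B$, and it creates a $\beta$-high circuit there with probability close to one. By contiguity, it thus suffices to bound by an arbitrary $p'$ the probability that $E^1_\B$ and such a circuit both occur, for boundary value $\beta$. On this event, the negative clusters meeting $55\B$ stay in $100\B$.

Fix $L$, and suppose the bound fails for every $\delta$. Take $\delta_j\to0$ and the corresponding $\eta_j$, which we may assume tend to zero. Take $k_j$ for which the bound fails, so large that w.h.p.\ each point of $Z_\B$ is within $\eta_jr$ of a negative cluster of diameter at least $r/2$. This is possible because $\beta$ is an upper bound. Rescale by $r$ and pass to a limit.

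With probability at least $p'$, offending pairs exist for infinitely many $j$. Let $(A',y)$ be a limit of them, and $x$ a limit of points of $A'$ nearest to $y$. Let $\mathsf C\ni x$ be the limit of the clusters passing within $\eta_j$ of those points. Let $W$ be the component of $y$ in $B(y,20)\setminus A'$. Then $W\cap\mathsf C=\emptyset$, since otherwise the discrete clusters would meet $W_{\delta_j}$. So $W$ lies in a complementary component $O$ of $\mathsf C$.

Near $x$, the set $\partial W$ consists of points on open continua of diameter at least $1$. These lie in large negative clusters, which are at positive mutual distance. Hence $\partial W\subset\mathsf C$ near $x$, and $W$ is relatively open and closed in $O$ there. As $O$ is a Jordan domain, an arc of $\partial O$ around $x$ lies in $\partial W$. Only finitely many pairs $(\mathsf C,O)$ are possible, since $O\supset B(y,9)$. So the diameter of this arc is at least a positive variable $\sigma$ that depends only on $h$.

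By (C3), there are finitely many pieces $\xi[u,u']$ such that, with probability at least $1-p'/2$, every such arc contains one of them that avoids the boundary of its domain. Their choice does not depend on $L$. For large $L$ this contradicts Proposition~\ref{prop:cover}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bridge}}
Consider again the exploration of $\{|\vp+f|\le a\}$. We use three events for an $r$-box. The first is $E^1_\B(\delta,\eta)$ for the field $\vp+f$. The second, $E^2_\B(\eta)$, is that for $\vp+f$ some $\beta$-high path in $100\B$ of diameter at least $r$ comes within $\eta r$ of $Z_\B$. The third, $E^3_\B$, is that $\vp_\B\ge-M/2$ and that $\vp$ has a $(-M)$-low path of diameter at least $r$ in $100\B$.

Open continua lie in $\Lo_\beta$, which is disjoint from $\Hi_\beta$. So $E^2_\B(\eta)$ has arbitrarily small probability when $\eta$ is small and $r$ is large. This is uniform in the boundary value, by contiguity for bounded values and by nets for large ones. Likewise $E^3_\B$ is uniformly unlikely for large $M$, since for any boundary value one of its two conditions is unlikely. By Lemmas~\ref{lem:sparse} and~\ref{lem:E1}, we can make each of the three families as sparse as we wish.

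Let $z$ be inside the circuit, with $\dist(z,A)\ge dN$. By \eqref{eq:L2} we may apply Lemma~\ref{lem:flat} with $t_0=-1$. Let $y$ be flat, let $\B$ be its $r$-box, and put $v=m(y)+f(y)\ge m(y)$. If $F$ misses $50\B$, then $(A,y)$ is admissible. For large $I$ and $N$ we obtain the following bounds, given $\F_A$.
\begin{itemize}
\item If $F$ misses $50\B$ and $|v-\beta|\le\theta$, then $E^1_\B(\delta,\eta_1)$ has probability at least $1/2$. Here $\eta_1$ is given by Lemma~\ref{lem:probe}(ii) with $\eps=1/4$, and $\theta\in(0,1)$ is so small that a shift by $\theta$ on $W_{\eta_1}$ costs at most $1/10$ in total variation.
\item If $F$ misses $50\B$ and $v\ge\beta+\theta$, then $E^2_\B(\eta)$ has probability at least $c(\theta)/2$, by Lemma~\ref{lem:probe}(i).
\item If $F$ meets $50\B$, then $E^3_\B$ has probability at least $1/2$, because $\vp_\B$ is conditionally Gaussian with mean at least $-2$.
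\end{itemize}

We choose the parameters in order. First take $L$ and $\delta$ such that \eqref{eq:transfer} bounds the measure of the first class by $1/10$. This fixes $\eta_1$ and $\theta$. Next take $\eps\ll\theta^2/C_1$. Take $\eta\le\eta_1$ and $M$ such that \eqref{eq:transfer} bounds the measure of each other class by $\eps$. Finally take $I$ large, and fix well separated large scales $r_i$ of the form $LN_k$. None of these choices depends on $f$. W.h.p.\ as $N\to\infty$,
\[
\omega_r(m\ge\beta-\theta)\le\tfrac1{10}+4\eps,\qquad\omega_r(m\ge\beta+\theta)\le4\eps .
\]
Consequently
\[
m(z)=\int m\,d\omega_r\le\beta-\theta+2\theta\big(\tfrac1{10}+4\eps\big)+\sqrt{4\eps C_1}\le\beta-\theta/2 .
\]
By Lemma~\ref{lem:crit}, $\beta-\theta/4$ is an upper bound. This contradicts the definition of $\beta$.\qed

\section{Blocked paths are high or low}\label{sec:class}

Put $b=\beta-2\lambda$.

\begin{thm}\label{thm:class}
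We have $b\ge0$. In every limit, a.s.\ each blocked continuum is contained in $\Hi_b$ or is contained in $\Lo_{-b}$.
\end{thm}

\subsection{Two ways to build a bridge}

\begin{lem}\label{lem:flip}
$\beta\ge2\lambda$.
\end{lem}
\begin{proof}
Suppose $b<0$. Take a zero-boundary field in $[-10,10]^2$ and its loop soup. Let $T=[-5,5]\times[-\eps/2,\eps/2]$. By \eqref{eq:small}, with probability bounded below all clusters meeting $T$ have diameter below $\eps/10$.

Add one loop that stays in the middle half of the strip $T$, meets a small disc around $(-4,0)$ and reaches $x_1=4$. Require also that its part in $\{|x_1|\le1/2\}$ lies in one component of its part in $\{|x_1|\le1\}$. Such loops have measure bounded below, so the resulting configuration still has probability bounded below. We may also ask that the cluster $\mathsf C$ of this loop be positive.

Let $A$ be the stopping set formed by all clusters meeting the small disc. Given $A$, the field off $A$ has boundary value $0$. Apply the isomorphism to $\vp-b$ there. With conditional probability bounded below, two $b$-high paths in $\{|x_1|<1\}$ join $\mathsf C\cap\{|x_1|<1/4\}$ to the lines $x_2=\pm4$. Together with a path in $\mathsf C$, they give a $b$-high vertical crossing of $[-1.5,1.5]\times[-4,4]$. Raising the field away from $T$ preserves all this. So by \eqref{eq:CM} we may also require $a$-high nets in the two rectangles $\{|x_1|\le2.2,\ 2\le\pm x_2\le3\}$.

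Let $R=[-2,2]\times[-2.5,2.5]$. An open continuum crossing $R$ horizontally would lie in $\Lo_\beta$. The domain $O$ of Lemma~\ref{lem:dual}(ii), for $J$ slightly larger than $R$, would then meet the $b$-high crossing. This is impossible. So, up to an event of vanishing probability, $R$ has a blocked vertical crossing, and it joins the two nets.

Now change the sign of $\vp$ on $A$. This preserves the law of $\vp$, the blocked vertices and the two nets. It makes $\mathsf C$ negative, hence $\beta$-low. We obtain a bridge in $\Omega=[-3,3]^2$, contradicting Theorem~\ref{thm:bridge}.
\end{proof}

\begin{lem}\label{lem:touch}
In the setting of Lemma~\ref{lem:probe}, let the field off $A$ have boundary value $t$, with $|t|\le b$. Given $\delta,\eps>0$ there is $\eta>0$ such that for large $r$, with probability at least $1-\eps$, no blocked path meets $W_\delta$ and leaves $W_\eta$.
\end{lem}
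\begin{proof}
Suppose not. Take counterexamples with $\eta\to0$ and use the conformal coordinates of the proof of Lemma~\ref{lem:probe}. There are $c>0$ and a closed disc $J\subset\mathbb D$ with the following property. For every $s>0$, with probability at least $c$ a blocked path joins $J$ to the circle of radius $1-s$. By \eqref{eq:smooth}, the same holds for the field in a smooth domain $g(\varrho\mathbb D)$, where $1-\varrho\ll s$. Select one such path, and let $\mu\ne0$ be a limit, as $s\to0$, of the distribution of its endpoint.

\textbf{Step 1.} We find Dobrushin values $b,\beta$ for which, with positive probability, a blocked continuum has points strictly on both sides of $\Gamma$. Since $b\ge|t|$, passing to these boundary values increases $|\vp|$ stochastically.

Suppose the support of $\mu$ has two points. By FKG, with probability bounded below uniformly in $s$, there are blocked paths to small neighborhoods of both, joined by a blocked net around $J$. Put one neighborhood in the interior of each arc. For small $s$, it is unlikely that $\Gamma$ comes within $2s$ of either neighborhood. This gives the claim.

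Suppose instead that $\mu$ is a single atom. Take the high arc to be so short an arc around it that $J$ is on the low side of $\Gamma$ with probability at least $1-c/4$. Then take $s$ small. This again gives the claim.

\textbf{Step 2.} On this event, choose a polygonal disc $\Omega$ with the blocked continuum in its interior. Choose two points of the continuum on opposite sides of $\Gamma$. Join them to points $e_2,e_4\in\partial\Omega$ by arcs in $\Omega\setminus\Gamma$. Thicken the arcs to regions $J_2,J_4\subset\Omega$, which lie on the high and the low side respectively. Some crosscut of $\Omega$ contained in $\Gamma$ separates $J_2$ from $J_4$. Choose $e_1,e_3$ very close to its ends.

By countability, we may take all these sets to be deterministic, together with a compact subset of the interior of $\Omega$ containing the blocked paths, and small discs $D_i$. The event keeps positive probability.

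Condition on $F^+$, which determines $\Gamma$ in the limit, and on the field outside the component of its complement that contains $J_4$. In this component the boundary value is $b\ge0$. The existence of the blocked path is increasing in $|\vp|$. By Lemma~\ref{lem:insert}, we may require an $a$-high net in $J_4$ at a bounded cost. Next condition on $F^-$, and work in the component containing $J_2$, where the boundary value is $\beta$. We obtain an $a$-high net in $J_2$ as well.

The two nets extend the blocked path to $e_2$ and $e_4$. By (C4), the frontier of $F^-$ provides a $\beta$-low path along the crosscut. This is a bridge, contradicting Theorem~\ref{thm:bridge}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:class}}
Let $|t|\le b$, and take a field with boundary value $t$ in a square. For a lattice line $T$, let $A_T$ be the union of $T$, the exterior, and the closed sign clusters of $\vp-t$ meeting $T$. Off $A_T$ the boundary value is $t$. By Lemma~\ref{lem:touch}, a blocked continuum $K$ that crosses $T$ lies in the limit of $A_T$. Using two parallel lines, we see that $K$ is covered by clusters, and so lies in one. Thus, for any field,
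\begin{equation}\label{eq:one}
K\subset\Hi_t\quad\text{or}\quad K\subset\Lo_t\qquad(t=-b,0,b).
\end{equation}

Suppose that with positive probability a point $x$ of a blocked continuum is not in $\Hi_b\cup\Lo_{-b}$. Then there are a deterministic annulus and a disc $U$ outside it, such that the following has probability bounded below: a blocked path joins the middle of the hole of the annulus to the middle of $U$, and $\{|\vp|>b\}$ does not cross the annulus.

This event is increasing in $|\vp|$ on $U$. By Lemma~\ref{lem:insert} we may also require a net in $U$ on which $|\vp|>\max(a,b)$. The path and the net form one blocked continuum, which meets $\Hi_b$ or $\Lo_{-b}$. By \eqref{eq:one} it lies in that set. By Lemma~\ref{lem:dual}(i), $\{|\vp|>b\}$ crosses the annulus, a contradiction. So $K\subset\Hi_b\cup\Lo_{-b}$, and \eqref{eq:one} with $t=0$ completes the proof.\qed

\section{Multi-scale analysis of the changes of sign}\label{sec:multi}

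\begin{thm}\label{thm:open}
If $a\ge a_c$ and $\beta(a)>2\lambda$, then $a>a_c$.
\end{thm}

\subsection{A two-arm estimate}

\begin{lem}\label{lem:arm}
For $\theta>0$ there is $c_\theta\in(0,1)$ with the following property. Let $\varrho<1/4$ and $C\le s\le\varrho N/4$. For the field in $Q(0,N)$ with any constant boundary value, the probability that $B(0,s)$ is joined to $\partial B(0,\varrho N)$ by both a $\theta$-high path and a $(-\theta)$-low path is at most $C_{\theta,\varrho}(s/N)^{2+c_\theta}$.
\end{lem}
\begin{proof}
Take the same boundary value in $Q(0,3N)$. We count the points $x\in s\mathbb Z^2\cap Q(0,N)$ around which the two paths exist. Call a cluster large if it meets $Q(0,2N)$ and has diameter at least $\varrho N/2$. Distinct clusters use distinct loops. So by (C1) and the BK inequality \cite{vdB}, the number of large loop clusters has bounded mean, uniformly over all subdomains.

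Reveal first the sign clusters attached to the boundary. Then reveal, one at a time, the clusters meeting a grid of mesh $\varrho N/10$. Let $A$ be the revealed set after the first stage, or just after a large cluster is found. The number of such stages has bounded mean. The two paths at $x$ lie in different clusters. So at one of these stages one path lies in $A$ and the other off $A$. By symmetry suppose the second is $\theta$-high.

Off $A$, the field $\vp-\theta$ has boundary value $-\theta$. By the isomorphism, each component of $\{\vp>\theta\}$ is a loop cluster $\mathsf C$ avoided by the excursions. Given the loops, $\mathsf C$ is avoided with probability $e^{-\theta^2\mathcal K/2}$, where $\mathcal K$ is the effective conductance between $\mathsf C$ and the boundary, which includes $A$.

Let $\nu$ be the number of $x$ for which both $A$ and $\mathsf C$ cross from $B(x,s)$ to $\partial B(x,\varrho N)$. Each annulus of ratio $2$ crossed by both sets contributes at least $c$ to $\mathcal K$. Using one annulus for each $x$, or all dyadic annuli around one $x$, we get $\mathcal K\ge c(\nu+\log(\varrho N/s))$ when $\nu\ge1$. Hence $\nu e^{-\theta^2\mathcal K/2}\le C(s/N)^{c\theta^2}$.

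The expected count is therefore at most $C(s/N)^{c\theta^2}$, and some $x$ has probability at most $C(s/N)^{2+c\theta^2}$. The Markov property in $Q(x,N)$ and \eqref{eq:CM}, with small $\eps$, transfer this bound to the field in $Q(x,N)$.
\end{proof}

\subsection{Defects}
Fix $a\ge a_c$ with $b>0$, and put $\theta=b/2$. Call an $R$-box $\B$ \emph{sound} if both of the following hold.
\begin{itemize}
\item Every blocked path in $10\B$ of diameter at least $R$ lies within distance $\zeta R$ of a connected subset of $\{|\vp|>b\}\cap20\B$.
\item No $0$-high path and $0$-low path in $20\B$, both of diameter at least $R/2$, come within $4\zeta R$ of each other.
\end{itemize}
Consider the field in $100\B$. The box is sound with probability close to one if $\zeta$ is small and then $R$ is large. For bounded boundary values this follows from Theorem~\ref{thm:class}, Lemma~\ref{lem:dual}(i) and $\Hi_0\cap\Lo_0=\emptyset$. For large ones it follows from nets. For fixed $R$, a small change of $a$ is unlikely to affect any vertex.

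So there are $\zeta_n\to0$, $R_n\to\infty$ and levels $a_n<a$ such that, at level $a_n$, a box fails to be sound with probability at most $1/n$, for every constant boundary value. From now on, blocked refers to the level $a_n$. We will show that $a_n\ge a_c$ for large $n$.

Let $\kappa\ge100$ and $L\ge100\kappa^2$ be constants to be fixed, and put $s_k=L^kR_n$. We define $k$-defects and $k$-signs inductively. The \emph{$0$-defects} are the $R_n$-boxes that are not sound. A blocked path is \emph{$k$-clean} if it has diameter at least $s_k$ and meets no $k$-defect. Paths may repeat vertices. Each $k$-clean path will have a $k$-sign, shared by all its $k$-clean subpaths.

A subpath of a $0$-clean path with diameter between $s_0$ and $2s_0$ follows a connected subset of $\{|\vp|>b\}$. By the second condition of soundness, overlapping subpaths give the same sign. This is the $0$-sign.

For a box with center $x$, let $X_k(x)$ be the event that at least one of the following occurs.
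\begin{itemize}
\item Some $k$-defect has its center at distance between $\kappa s_k$ and $s_{k+1}/\kappa$ from $x$.
\item Two $k$-clean paths of opposite $k$-signs cross the annulus around $x$ with radii $2\kappa s_k$ and $s_{k+1}/10\kappa$.
\end{itemize}
A \emph{$(k+1)$-defect} is a $k$-defect for which $X_k$ occurs.

Let $\gamma$ be $(k+1)$-clean. Remove its vertices in $k$-defects, and call a remaining piece long if its diameter is at least $s_{k+1}/4\kappa$. If $\gamma$ meets a $k$-defect centered at $x$, then $X_k(x)$ fails. So all $k$-defects reached from it through short pieces are centered within $\kappa s_k$ of $x$. It follows that a long piece exists. It also follows that two consecutive long pieces both cross the second annulus around one such $x$, and so have the same $k$-sign. This common sign is the $(k+1)$-sign of $\gamma$. It is shared by all $(k+1)$-clean subpaths.

Three properties follow by induction.
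\begin{itemize}
\item[(S1)] Whether a box is a $k$-defect depends on the field within distance $20s_k$. The event $X_k(x)$ depends on the field in the annulus with radii $\kappa s_k/2$ and $2s_{k+1}/\kappa$.
\item[(S2)] A $k$-clean path that is $a$-high is positive, and one that is $(-a)$-low is negative.
\item[(S3)] Let $x$ lie on a negative $k$-clean path, at distance at least $3s_{j+1}$ from every $j$-defect for each $j<k$. Then $x$ is within $\zeta_nR_n$ of a $(-b)$-low path of diameter at least $R_n/2$.
\end{itemize}
For (S3), take nested subpaths through $x$ of diameter about $s_j$. Each is a single long piece, so they all have the same sign.

Let $T_k(x)$ be the following event: every $k$-clean path in $Q(x,s_{k+1}/4)$ with $k$-sign $\sigma$ lies within distance $s_k$ of a connected subset of $\{\sigma\vp>\theta\}\cap Q(x,s_{k+1}/2)$. Our induction hypothesis is
\begin{equation}\tag{$\mathrm H_k$}
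\PP(T_k(x)^c)\le L^{-3}\ \text{ in $Q(x,s_{k+1})$, for every constant boundary value.}
\end{equation}

\begin{lem}\label{lem:defect}
One can fix $\kappa$ such that the following holds for all large $L$, all large $n$ and all $k$. Suppose $(\mathrm H_j)$ holds for $j<k$, and take a field with constant boundary value. Then a square of side $s_{k+1}$, at distance at least $100s_k$ from the boundary, meets a $k$-defect with probability at most $p_k:=\delta_nL^{-c_\theta k/4}$, where $\delta_n\to0$.
\end{lem}
\begin{proof}
We use induction on $k$. Let $j<k$. On $X_j(x)$, either there is a $j$-defect in the first annulus, or $T_j(x)$ fails, or the two paths of Lemma~\ref{lem:arm} cross from radius $3\kappa s_j$ to radius $s_{j+1}/20\kappa$. So for the field in $Q_j=Q(x,s_{j+1})$ with constant boundary value,
\[
\PP(X_j(x))\le q:=2L^{-3}+C_\kappa L^{-2-c_\theta}.
\]

Now condition the ambient field outside $Q_j$. This determines $X_i(x)$ for $i>j$. The harmonic extension oscillates by at most $CO_{Q_j}/\kappa$ on $B(x,3s_{j+1}/\kappa)$. By \eqref{eq:CM}, the conditional probability of $X_j(x)$ is at most $\exp(CO_{Q_j}^2/\eps\kappa^2)\,q^{1-\eps}$. Integrate from the inside out, and remove the exponential factors by H\"older's inequality and Lemma~\ref{lem:sparse}(i). If $\kappa$ is large in terms of $\eps$, we get
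\[
\PP(X_0(x)\cap\dots\cap X_{k-1}(x))\le(Cq^{1-2\eps})^k\le L^{-(2+c_\theta/2)k}.
\]
For the last inequality, take $\eps$ small in terms of $c_\theta$, then fix $\kappa$, then take $L$ large.

A $k$-defect is also a $0$-defect, and by Lemma~\ref{lem:sparse} the probability of the latter tends to zero with $n$. Interpolate between the two bounds and sum over the $O(L^{2k+2})$ boxes.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:open}}
We claim that if $L$ is large, then for all large $n$ the hypothesis $(\mathrm H_k)$ holds for every $k$. Otherwise, along a sequence of $n$, let $k=k_n$ be the first index at which it fails. Put $N=s_{k+1}$. Lemma~\ref{lem:defect} is available up to level $k$.

If the boundary value is very large in absolute value, then with probability at least $1-L^{-4}$ there is a net of mesh $s_k/10$ on which $|\vp|>\max(a,\theta)$. In the absence of $k$-defects, (S2) then gives $T_k$. So the offending boundary values are bounded. By contiguity, it suffices to prove that $T_k(0)$ holds w.h.p.\ for one fixed boundary value.

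If $k_n$ is bounded, then w.h.p.\ there are no $0$-defects in the bulk. In the limit each clean path lies in $\Hi_b$ or $\Lo_{-b}$ according to its sign, and Lemma~\ref{lem:dual}(i) gives $T_k(0)$. So assume $k_n\to\infty$.

\textbf{Step 1.} Fix $M>\max(a,b)$, and run the exploration with $\mathcal S$ the set of blocked vertices, allowing diagonal steps. We show that
\begin{equation}\label{eq:neg}
\text{the limit of $A$ is contained in }\A^{-\theta}.
\end{equation}
The exposed vertices of $A$ are open or belong to $F$. Hence $m\le a$ off $A$.

Take $k'=\lceil(1-c')k\rceil$ with $c'$ small. By Lemma~\ref{lem:defect}, outside an event of probability $CL^{-ck}$ there is no $k'$-defect in $Q(0,0.95N)$. The set $\mathcal C$ is connected and contains the circuit. So by (S2), all its $k'$-clean paths are then negative.

To check Lemma~\ref{lem:contain}(i), take $\ell=s_{k'}$. If an $\ell$-box $\B$ comes within distance $2$ of $\mathcal C$, then by (S2) there is no $a$-high circuit in $5\B\setminus3\B$. Thus $\vp_\B\le a+Y_\B$, where $Y_\B$ is $\vp_\B$ minus the highest level of such a circuit. By the estimate for nets in $10\B$, we have $\EE(Y_\B)_+^2\le C$. The exceptional event contributes a bounded amount, since $\vp_\B$ has variance $O(k)$. On all other boxes $m\le a$.

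To check (ii), let $z$ be inside the circuit with $\dist(z,A)\ge dN$, and let $\eps>0$. Apply Lemma~\ref{lem:flat} with $t_0=-b$ and scales $r_i$ equal to fixed fractions of $R_n/100$. Let $y$ be flat, with $m(y)\ge-b+\eps$. By Lemma~\ref{lem:probe}(i), with conditional probability at least $c(\eps)/2$, a $(-b)$-high path of diameter at least $r$ comes within $\eta r+2$ of $\mathcal C$ near $y$. By (S3), outside the exceptional event one of two things then happens:
\begin{itemize}
\item for some $j<k'$, the $s_{j+1}$-box of $y$ is within $10s_{j+1}$ of a $j$-defect;
\item near the $r$-box of $y$, a $(-b)$-high path and a $(-b)$-low path, both of diameter at least $r$, come within $2\eta r$ of each other.
\end{itemize}
By Lemma~\ref{lem:sparse}, the boxes of the first kind are $Cp_j^c$-sparse, and $\sum_jp_j^c\to0$. Those of the second kind are as sparse as we wish when $\eta$ is small, because $\Hi_{-b}\cap\Lo_{-b}=\emptyset$. The errors in \eqref{eq:transfer} for all these families have total expectation tending to zero.

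Choosing $\eta$ small and then $I$ large, we make $\omega_r(m\ge-b+\eps)$ arbitrarily small w.h.p. Since $m\le a$, we get $m(z)\le-b+2\eps$ w.h.p. Lemma~\ref{lem:contain} proves \eqref{eq:neg}.

\textbf{Step 2.} Every blocked continuum in the central part of the square lies in $\Hi_\theta\cup\Lo_{-\theta}$. Suppose not. Then, with probability bounded below, a blocked path goes from very near a fixed point $x$ to $\partial B(x,4\rho)$, while $\{|\vp|>\theta\}$ does not cross a fixed annulus around its starting point inside $B(x,\rho)$.

Let $J$ be a ring from $\partial B(x,3\rho)$ almost to the boundary. We may also require that $F$ reaches well into $J$, since this has probability close to one. Apply Lemma~\ref{lem:insert} with $U$ the complement of $\overline{B(x,2\rho)}$. It gives a net in $J$ on which $|\vp|>M$. This net belongs to $F$, so the start of the blocked path belongs to $\mathcal C$. This contradicts \eqref{eq:neg}.

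By Sierpi\'nski's theorem and Lemma~\ref{lem:dual}(i), each $k$-clean path in $Q(0,N/4)$ is therefore w.h.p.\ within $o(N)$ of one connected subset of $\{|\vp|>\theta\}\cap Q(0,N/2)$.

\textbf{Step 3.} It remains to see that this subset has the $k$-sign of the path. Fix $i$ and put $j=k-i$. W.h.p.\ there are no $j$-defects, so the $j$-sign of the path equals its $k$-sign.

Call a box of side $s_{j+1}/100$ bad if $T_j$ fails at its center. Call it bad also if, near it, a $\theta$-high path and a $(-\theta)$-low path, both of diameter at least $s_{j+1}/200$, come within $2s_j$ of each other. By $(\mathrm H_j)$ and Lemmas~\ref{lem:arm} and~\ref{lem:sparse}, the bad boxes are $CL^{-c}$-sparse.

If the signs disagree, every box met by the path is bad. There is then a chain of at least $cL^{i-1}$ bad boxes. For large $L$, a Peierls argument shows that the probability of this tends to zero as $i\to\infty$. Hence $T_k(0)$ holds w.h.p., and the claim is proved.

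\smallskip
Fix a large $n$, and suppose $a_n<a_c$. Consider the zero-boundary field in $Q(0,s_{k+1})$ as $k\to\infty$. With probability bounded below, two disjoint regions of the bulk contain an $a$-high net and a $(-a)$-low net. By Theorem~\ref{thm:main}(a) and planar duality, w.h.p.\ a blocked path in the bulk joins them. By (S2), there must then be a $k$-defect. But $p_k\to0$. So $a_c\le a_n<a$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:end}
Part (a) was proved in Section~\ref{sec:ac}. Part (c) follows from Lemma~\ref{lem:flip} and Theorem~\ref{thm:open}. A path that is open for $\vp$ at level $a$ is open for $\vp+\delta$ at level $a+\delta$. Hence $\beta(a+\delta)\ge\beta(a)+\delta$.

For (b), let $\Lambda$ be a limit of $\Lambda_N$. Each point of $\Lambda\cap D$ lies on open continua that come arbitrarily close to $\partial D$. By Theorem~\ref{thm:bridge} and Lemma~\ref{lem:dual}(i), connected $\beta$-low sets follow these continua. Off the $\beta$-low cluster of the boundary, the field has boundary value $\beta$. So by Lemma~\ref{lem:probe}(ii), the point cannot be at positive distance from $\A^\beta$. By symmetry,
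\[
\Lambda\subset\A^\beta\cap\A_{-\beta}=\A_{-\beta,\beta}.
\]

Conversely, let $y\in D\setminus\Lambda$. By planar duality, blocked circuits surround a fixed disc around $y$. Let $K\subset\overline D$ be a limit of them. By Lemma~\ref{lem:touch} with $t=0$, either $K\subset D$ or $K=\partial D$.

The second case has probability zero. Indeed, $|\vp_N|$ is dominated by the absolute value of the zero-boundary field in a larger square. For that field, \eqref{eq:one} would put the fixed curve $\partial D$ inside a cluster, contrary to (C1).

So $K\subset D$, and by Theorem~\ref{thm:class} and symmetry we may assume $K\subset\Hi_b$. Apply Lemma~\ref{lem:dual}(ii) to $-\vp$. The resulting Jordan domain contains $y$, because $K$ surrounds a disc around $y$. Hence no $(b+2\lambda)$-low continuum from $y$ comes close to $\partial D$. That is, $y\notin\A^\beta$. We conclude that $\Lambda=\A_{-\beta,\beta}$ in every limit, which proves (b).

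Finally we justify Remark~\ref{rem:cross}. On the event in \eqref{eq:small}, by \eqref{eq:one} no blocked continuum crosses the given rectangle. By duality, an open path crosses it in the other direction.\qed

\begin{thebibliography}{99}
\bibitem{AGS} J.~Aru, C.~Garban and A.~Sep\'ulveda. Percolation for 2D classical Heisenberg model and exit sets of vector valued GFF. arXiv:2212.06767.
\bibitem{ALS1} J.~Aru, T.~Lupu and A.~Sep\'ulveda. First passage sets of the 2D continuum Gaussian free field. \emph{Probab. Theory Related Fields} 176 (2020).
\bibitem{ALS2} J.~Aru, T.~Lupu and A.~Sep\'ulveda. The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. \emph{Comm. Math. Phys.} 375 (2020).
\bibitem{ALS3} J.~Aru, T.~Lupu and A.~Sep\'ulveda. Excursion decomposition of the 2D continuum GFF. arXiv:2304.03150.
\bibitem{AS} J.~Aru and A.~Sep\'ulveda. Two-valued local sets of the 2D continuum Gaussian free field: connectivity, labels, and induced metrics. \emph{Electron. J. Probab.} 23 (2018).
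\bibitem{ASW} J.~Aru, A.~Sep\'ulveda and W.~Werner. On bounded-type thin local sets of the two-dimensional Gaussian free field. \emph{J. Inst. Math. Jussieu} 18 (2019).
\bibitem{vdB} J.~van den Berg. A note on disjoint-occurrence inequalities for marked Poisson point processes. \emph{J. Appl. Probab.} 33 (1996).
\bibitem{DL} J.~Ding and L.~Li. Chemical distances for percolation of planar Gaussian free fields and critical random walk loop soups. \emph{Comm. Math. Phys.} 360 (2018).
\bibitem{FX} X.~Fang and Y.~Xu. Tightness of bulk crossing heights for the planar discrete Gaussian free field. arXiv:2611.20051.
\bibitem{GNQ} Y.~Gao, P.~Nolin and W.~Qian. Percolation of discrete GFF in dimension two II. Connectivity properties of two-sided level sets. arXiv:2409.16273.
\bibitem{GZ} Y.~Gao and F.~Zhang. On the chemical distance exponent for the two-sided level set of the two-dimensional Gaussian free field. \emph{ALEA} 19 (2022).
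\bibitem{GM} E.~Gwynne and J.~Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223 (2021).
\bibitem{LJ} Y.~Le Jan. \emph{Markov paths, loops and fields}. Lecture Notes in Math. 2026, Springer, 2011.
\bibitem{L1} T.~Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44 (2016).
\bibitem{L2} T.~Lupu. Convergence of the two-dimensional random walk loop-soup clusters to CLE. \emph{J. Eur. Math. Soc.} 21 (2019).
\bibitem{SS1} O.~Schramm and S.~Sheffield. Contour lines of the two-dimensional discrete Gaussian free field. \emph{Acta Math.} 202 (2009).
\bibitem{SS2} O.~Schramm and S.~Sheffield. A contour line of the continuum Gaussian free field. \emph{Probab. Theory Related Fields} 157 (2013).
\end{thebibliography}
\end{document}
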